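\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\kk}{\Bbbk}
\newcommand{\OC}{\mathcal O}\newcommand{\AC}{\mathcal A}
\newcommand{\BC}{\mathcal B}\newcommand{\GC}{\mathcal G}
\newcommand{\KC}{\mathcal K}\newcommand{\UC}{\mathcal U}
\newcommand{\TT}{\mathbf T}
\newcommand{\sH}{\mathsf H}\newcommand{\sM}{\mathsf M}
\newcommand{\sC}{\mathsf C}\newcommand{\sX}{\mathsf X}
\newcommand{\gm}{\mathfrak m}\newcommand{\ga}{\mathfrak a}
\newcommand{\gt}{\mathfrak t}
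\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\rem}{\smallskip\noindent\textit{Remark:~}}

\begin{document}

\title[Torsion cohomology classes and $K$-theory]
{Torsion cohomology classes of Kottwitz's Shimura varieties and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an anisotropic special unitary group of degree $d$ attached to a CM field $F$, for instance one
of the groups coming from a division algebra which underlie the simple Shimura varieties of Kottwitz. For
every prime $l$ outside an explicit finite set, we compute the $\Z_l$-homology of its congruence lattices in
$SU(a,b)$ in degrees less than $\min(a,b,\lfloor (d-1)/2\rfloor)$. It is the homology of the product of the
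compact dual with Eilenberg--MacLane spaces built from the groups $K_{2j-2}(\OC_F)$. We also determine all the
$l$-torsion in the homology of cocompact lattices in $p$-adic unitary groups of rank
$\lfloor (d-1)/2\rfloor$, and an explicit direct summand of the homology of Kottwitz--Harris--Taylor
varieties. These torsion groups are built from Selmer groups, whose orders are $L$-values, and they occur at
level prime to $l$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bloch--Kato conjecture predicts that special values of $L$-functions measure the size of Selmer groups.
Here is a case where this is known. Let $F/F^+$ be a CM extension, $c$ its complex conjugation and $\eta$ its
quadratic character. For $j\geq 2$ and a prime $l>j+1$ unramified in $F$, put
$$A_j=\bigl(K_{2j-2}(\OC_F)\otimes\Z_l\bigr)^{c=(-1)^j}.$$
By the theorem of Rost and Voevodsky \cite{Voe}, $A_j$ is the corresponding eigenspace of
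$H^2(\OC_F[1/l],\Z_l(j))$. It is therefore dual to the Selmer group of $\Q_l/\Z_l(1-j)\otimes\eta^j$, and by
Wiles \cite{Wil} its order is the $l$-part of $L(1-j,\eta^j)$.

Ribet's method finds elements of Selmer groups from congruences between tempered and non tempered automorphic
representations. Boyer proposed to obtain such congruences from torsion in the cohomology of
Kottwitz--Harris--Taylor (KHT) Shimura varieties. In \cite{Boy1} he constructs torsion classes without
shrinking the level at $l$, starting from a non tempered representation and a congruence condition at one
finite place, and he suggests that they should lead to elements of Selmer groups. In the other direction,
\cite{Boy2} and \cite{CS} show that there is no torsion at generic maximal ideals, and \cite{AHTW} gives
uniform annihilators for quasi-split unitary groups. None of these results says what the torsion is.

Rationally, the cohomology of a cocompact lattice below the rank comes from the trivial representation; see
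\cite{BW} for real groups and \cite{Gar} for $p$-adic groups. Calegari and Venkatesh \cite[\S4.5]{CV} expect
the corresponding torsion to be related to $K$-theory, and give evidence for forms of $PGL_2$; see also
\cite{Hut}. For isotropic classical groups such a relation follows, in a stable range, from homological
stability; compare \cite{DF} and \cite{Cal}. The unitary group of a division algebra has no unipotent elements
and belongs to no stable family. We show that its homology is nevertheless given by $K$-theory.

The groups we consider are described in \S\ref{s-setup}. They include the derived groups of those of
\cite{HT} and \cite{Boy1}. We write $X_K$ for the connected Shimura variety of level $K$. The prime $l$ is
\emph{good} if $l>2d+1$, if $l$ is unramified in $F$, and if $l\nmid q_v\prod_{j\leq d}(q_v^j-1)$ for the
finitely many places $v$ where the level is not hyperspecial. Put
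$$k=\Bigl\lfloor\frac{d-1}{2}\Bigr\rfloor,\qquad \KC=\prod_{j=2}^d K(A_j,2j-2),$$
a product of Eilenberg--MacLane spaces.

\begin{thm*}
Let $l$ be a good prime.
\begin{enumerate}[(1)]
\item If the signature is $(a,b)$ with $1\leq a\leq b$, and $\Gr$ is the Grassmannian of $a$-planes in
$\mathbb C^d$, then
$$H_i(X_K,\Z_l)\simeq H_i(\Gr\times\KC,\Z_l)\qquad\text{for } i<\min(a,k).$$
\item Let $I$ be a definite group and $w$ a good inert place (Definition \ref{d-good}) at which $I$ has rank
$k$. The cocompact lattice $\Gamma_K=I(F^+)\cap K^w$ of $I(F_w^+)$ satisfies
$$H_i(\Gamma_K,\Z_l)\simeq H_i(\KC,\Z_l)\qquad\text{for } i<k.$$
\item If $X_K$ is of KHT type, that is $a=1$, then for $i<k$ the group $H_i(\KC,\Z_l)$ is a direct summand of
$H_i(X_K,\Z_l)$. It is the part on which the Frobenius of the supersingular locus at a good inert place is
unipotent modulo $l$.
\end{enumerate}
\end{thm*}

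As $\Gamma_K$ has cohomological dimension $k$, part (2) gives all of its $l$-torsion. There is some if and only
if $l$ divides $L(1-j,\eta^j)$ for some $j$ with $2\leq 2j-2<k$, and then $H_{2j-2}(\Gamma_K,\Z_l)\simeq A_j$
for the least such $j$. In (1) the bound is the real rank, unless $a=b$. For hermitian forms it cannot be
raised beyond the rank, even rationally \cite[Ch.~VIII]{BW}. We do not treat the primes which are not good,
nor non constant coefficients, nor the complementary summand in (3).

The proof has three steps.
\begin{itemize}
\item Below the rank, the split places act trivially on the mod $l$ cohomology at infinite level. This is a
Lefschetz theorem on the Grassmannian, transported by the Hodge--Tate period map. A second Lefschetz theorem,
at an inert place, expresses the same cohomology through automorphic forms on a definite group.

\item We patch these forms at the maximal ideal of the trivial representation. The auxiliary places have
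trivial residual Frobenius, so the Taylor--Wiles method \cite{TW} does not apply as it stands. If $\tau$ and
$\phi$ denote inertia and Frobenius at such a place, the original level is cut out by the condition $\tau=1$.
We impose instead that $\tau-\nu\phi$ be scalar, for an indeterminate $\nu$. This kills the relevant Selmer
groups, and we prove that only the constant functions are left.

\item The first step allows us to return from generic $\nu$ to $\nu=0$. Both cases are computed by Koszul
complexes on one polynomial algebra, whose generators come from \'etale Chern classes. The Selmer groups
measure the failure of exactness at $\nu=0$.
\end{itemize}
Auxiliary places with trivial Frobenius are taken from Hamblen and Ramakrishna \cite{HR}, transverse local
conditions from Mazur and Rubin \cite{MR}, patching with ultrafilters from Scholze \cite{Sch2}, and the use of
Chern classes from Soul\'e \cite{Sou} and Deligne \cite{Del}.

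\section{Cohomology below the rank}

\subsection{Shimura varieties of Kottwitz type}\label{s-setup}

Let $F$ be a CM field containing an imaginary quadratic field. Let $B$ be a central simple $F$-algebra of
degree $d\geq5$, of one of the following two kinds:
\begin{itemize}
\item a division algebra which is split or a division algebra at every place;
\item the algebra $M_d(F)$, with $F^+\neq\Q$.
\end{itemize}
Let $G/F^+$ be the special unitary group of an involution of the second kind on $B$. We assume that $G$ is
$SU(a,b)$, with $a\leq b$, at one real place, and compact at the others. When $a=0$ we write $I$ in place of
$G$.

A \emph{level} is an open compact subgroup $K=K_\Sigma\prod_{v\notin\Sigma}K_v$ of $G(\A^\infty_{F^+})$, where
$\Sigma$ is finite, $K_\Sigma$ is torsion free and the other $K_v$ are hyperspecial. For $a\geq1$, the quotient
$X_K$ of the symmetric domain by $G(F^+)\cap K$ is smooth and projective of dimension $ab$. These varieties
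form the neutral component of the tower of PEL Shimura varieties of the similitude group. We write $q_v$ for
the order of the residue field at $v$, $\epsilon$ for the cyclotomic character and $\omega$ for its reduction.

\begin{defin}\label{d-good}
A prime $l$ is \emph{good} if $l>2d+1$, $l$ is unramified in $F$, and
\begin{equation}\label{e-banal}
l\nmid q_v\textstyle\prod_{j=1}^d(q_v^j-1)
\end{equation}
for every place $v$ of $F$ above $\Sigma$. A \emph{good inert place} is a place $w$ of $F^+$ of degree one,
inert in $F$, such that \eqref{e-banal} holds above $w$, and whose residue characteristic $p$ is odd,
unramified in $F$ and not below $\Sigma$.
\end{defin}

We fix a good prime $l$ and a good inert place $w$. Such places exist: take $p$ a primitive root modulo $l$
whose Frobenius in the Galois closure of $F$ is $c$. For a definite group $I$ we prescribe the level only away
from $w$.

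\begin{nota}
Let $\Spl$ be the set of places of $F^+$ of degree one, split in $F$, whose residue characteristic is
unramified in $F$, prime to $2lp$ and not below $\Sigma$. For $v\in\Spl$ we choose a place of $F$ above $v$,
again written $v$, and identify $(G(F_v^+),K_v)$ with $(SL_d(F_v),SL_d(\OC_v))$. Let $H$ be the restricted
product of these groups.
\end{nota}

Let $(Y_U)$ be a tower such as $(X_K)$, in which only the level $U\subset H$ varies. It has a cohomology
complex $C(Y,\Lambda)$ in the derived category of smooth $\Lambda[H]$-modules, with
$R\Gamma(U,C(Y,\Lambda))=R\Gamma(Y_U,\Lambda)$.

\begin{defin}
The tower $Y$ is \emph{trivial below $n_0$} if $H$ acts trivially on $H^i(C(Y,\F_l))$ for all $i<n_0$.
\end{defin}

\subsection{Action of the split places}

\begin{propo}\label{p-trivial}
The tower $X$ is trivial below $a$.
\end{propo}

\begin{proof}
Let $v\in\Spl$ have residue characteristic $q$. Let $\mathcal S$ be the perfectoid Shimura variety of the
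similitude group, with infinite level at $q$ and any small level elsewhere. Let $D\subset\Q_q^d$ be spanned by
the first basis vector and $E$ by the first $d-1$. Let $N\subset SL_d(\Z_q)$ be the group of transvections with
direction $D$ and hyperplane $E$. The group $SL_d(\Q_q)$ is perfect and normally generated by $N$. By
Hochschild--Serre it is thus enough to show that $N$ acts trivially on $H^i(\mathcal S,\F_l)$ for $i<a$.

The Hodge--Tate period map $\pi$ takes values in the Grassmannian of subspaces $\mathcal W$ of dimension $a$
(or $b$; the argument is symmetric). We use two results of Caraiani and Scholze.
\begin{enumerate}[(i)]
\item The complex $\mathcal P$ of nearby cycles of $R\pi_*\F_l$, on the special fibre of the standard model of
the Grassmannian, is a filtered colimit of complexes in perverse degree $ab$. This is
\cite[Prop.~6.1.3]{CS}, whose proof applies to the affinoids of \cite[Thm.~IV.1.1]{Sch1}.
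\item The stalk of $R\pi_*\F_l$ at a point is the cohomology of the Igusa variety which trivializes the special
fibre of the $q$-divisible group attached to that point \cite[Thm.~4.4.4]{CS}.
\end{enumerate}

Put $Z=\{D\subset\mathcal W\subset E\}$. Its complement is the union of $U_1=\{\mathcal W\not\subset E\}$ and
$U_2=\{D\not\subset\mathcal W\}$. The natural maps
$$U_1\to\Gr(a-1,E),\qquad U_2\to\Gr(a,\Q_q^d/D),\qquad U_1\cap U_2\to\Gr(a-1,E/D)$$
are affine, and their targets have dimensions $ab-b$, $ab-a$ and $ab-(d-1)$. The same holds on special fibres.
By (i) and Artin's theorem, $H^i_c(-,\mathcal P)$ vanishes on these three open sets for $i<b$, $i<a$ and
$i<d-1$ respectively. By Mayer--Vietoris it vanishes on their union for $i<a$.

So for $i<a$ restriction to the special fibre of $Z$ is injective. A fortiori so is restriction to the open
Bia\l{}ynicki-Birula cell attracted to it by $\lambda(x)=\mathrm{diag}(x^{-1},1,\dots,1,x)$. If $Z_0$ is the
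tube of this cell, $H^i(\mathcal S,\F_l)$ therefore injects into $H^i(\pi^{-1}Z_0,\F_l)$. By equivariance the
same is true for the quasi-compact open sets $\lambda(q^m)Z_0$. They decrease to $Z$, so
$$H^i(\mathcal S,\F_l)\hookrightarrow H^i(Z,R\pi_*\F_l)\qquad(i<a).$$

The pro-$q$ group $N$ fixes $Z$ pointwise, so it remains to see that it acts trivially on the stalks. At a
point of $Z$, and for $g\in N$, the endomorphism $g-1$ of the $q$-divisible group factors through a map
$\Q_q/\Z_q\to\mu_{q^\infty}$. It vanishes on the special fibre, and we conclude by (ii).
\end{proof}

\subsection{The basic locus at an inert place}\label{s-basic}

Suppose $a\geq1$, and choose $\mathbb C\simeq\overline\Q_p$ carrying the non compact real place to $w$. Then
$X_K$ has good reduction $\overline X_K$. Let $I$ be the definite inner form attached to its basic locus. It is
isomorphic to $G$ at all finite places other than $w$.

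The group $J=I(F_w^+)$ is the group of fixed points of a Frobenius $\sigma$ of $SL_d(\breve\Q_p)$, which acts on
the affine Dynkin diagram $\Z/d$ by $i\mapsto a-i$. So $J$ has rank $k$, except that it has rank $k+1$ when
$a$ and $d$ are both even. The group $\Gamma_K=I(F^+)\cap K^w$ acts freely and cocompactly on the building
$\BC$ of $J$. By \eqref{e-banal} the parahoric subgroups of $J$ have pro-order prime to $l$.

We recall the following facts, in which schemes are taken up to perfection.
\begin{enumerate}[(a)]
\item The Ekedahl--Oort strata of $\overline X_K$ are affine, and the number of strata of dimension $i$ is the
Betti number $b_{2i}(\Gr)$. The union $Y_K$ of those of dimension at most $k$ is closed \cite{ViW,GK}.

\item An element of length at most $k$ of the affine Weyl group misses some $\sigma$-orbit of simple
reflections, so $Y_K$ lies in the basic locus. We have $Y_K=\Gamma_K\backslash\widetilde Y$, compatibly with
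Hecke operators. Each stratum of $\widetilde Y$ has the form $J\times^PZ$, where $P$ is parahoric and $Z$ is a
classical Deligne--Lusztig variety. See \cite[Thm.~6.30]{RZ}, \cite[\S\S2--4]{GH} and \cite[\S5]{GHN}.

\item The points of the Rapoport--Zink space are the vertices $y$ of type $0$ in the building of
$SL_d(\breve\Q_p)$ which are adjacent to $\sigma y$. Such a vertex lies in $\widetilde Y$ if it belongs to a
chamber $\mathfrak c$ at distance at most $k$ from $\sigma\mathfrak c$ \cite[\S3]{GH}.

\item If $a=1$, then $Y_K$ is the whole supersingular locus. The building $\BC$ is the order complex of the
set of vertex lattices $\mathsf L$, and $\widetilde Y$ is covered by smooth projective connected varieties
$Y_{\mathsf L}$, stratified by Deligne--Lusztig varieties of Coxeter type. For each point $z$, the $\mathsf L$
with $z\in Y_{\mathsf L}$ are those containing one particular vertex lattice \cite{VoW}.
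\end{enumerate}
By (a) and Artin's theorem,
\begin{equation}\label{e-lef}
H^i(X_K,\F_l)\to H^i(Y_K,\F_l)\ \text{ is bijective for $i<k$ and injective for $i=k$.}
\end{equation}

\begin{lemma}\label{l-omega}
The equivariant cohomology $H^*_J(\widetilde Y,\Z_l)$ is free, and has the Betti numbers of $\Gr$ in degrees at
most $2k$. Also $H_J^*(\BC,\Z_l)=\Z_l$.
\end{lemma}

\begin{proof}
A stratum contributes $H^*_c(Z,\Z_l)^P$. By Lang's theorem, the quotient of a Deligne--Lusztig variety by its
finite group is an affine space, up to an affine bundle and the action of a finite torus. So this contribution
is $\Z_l$, in degree $2\dim Z$. For the last assertion note that $J\backslash\BC$ is a simplex.
\end{proof}

\begin{propo}\label{p-building}
Suppose that $J$ has rank $k$.
\begin{enumerate}[(1)]
\item If $a=1$, then $H^*(\Gamma_K,\Z_l)$ is the direct summand of $H^*(Y_K,\Z_l)$ on which the Frobenius
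$\sigma^2$ is unipotent modulo $l$.
\item If $a\geq k$, then $H^*(\Gamma_K,\F_l)\to H^*(Y_K,\F_l)$ is injective.
\end{enumerate}
\end{propo}

\begin{proof}
Consider a Coxeter variety for the reductive quotient of a parahoric subgroup of $J$. Its compactly supported
$\Z_l$-cohomology is free, by the following argument from \cite{Dud}. The group has order prime to $l$. The
cuspidal part lies in the middle degree, because the variety is affine and its boundary is induced. The rest is
treated by induction, as the quotient by the unipotent radical of a maximal parabolic subgroup is the product
of $\mathbb G_m$ with a smaller Coxeter variety \cite{Lus}. By \cite{Lus} and Deligne's bound, the eigenvalues
of $\sigma^2$ on its $H^i_c$ are of the form $(-p)^m$ with $0\leq m\leq i$.

Let $Z$ be smooth, projective, connected, of dimension at most $k$, and stratified by such varieties. The
$(-p)^m$ with $0\leq m\leq 2k$ are distinct modulo $l$. Poincar\'e duality then shows that the only eigenvalue
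of $\sigma^2$ on $H^i(Z,\F_l)$ is $(-p)^i$.

Now suppose that a $J$-scheme $\widetilde Z$ is covered by such varieties $Z_x$, indexed equivariantly by the
simplices of $\BC$. Suppose that for each point $z$ the $x$ with $z\in Z_x$ form a finite contractible
subcomplex. There is then a spectral sequence
$$E_1^{s,t}=\bigoplus_{x\in\Gamma_K\backslash\BC,\ \dim x=s}H^t(Z_x)\ \Longrightarrow\
H^{s+t}(\Gamma_K\backslash\widetilde Z).$$
Its row $t=0$ computes $H^*(\Gamma_K)$, and $\sigma^2-1$ is invertible on the other rows. So $H^*(\Gamma_K)$ is
the unipotent part of $H^*(\Gamma_K\backslash\widetilde Z)$, with coefficients in $\Z_l$ or $\F_l$. Taking
$Z_x=Y_{\mathsf L}$, where $\mathsf L$ is the smallest vertex of $x$, gives (1).

For (2), choose simple reflections $s_0,\dots,s_k$ representing the $\sigma$-orbits. Let $\widetilde Z$ be the
scheme of chambers $\mathfrak c$ such that the relative position of $(\mathfrak c,\sigma\mathfrak c)$ is a
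proper subword of $s_0\cdots s_k$. Let $Z_x$ consist of those containing $x$. It is the smooth compactification
of a Coxeter variety, and the $x$ with $\mathfrak c\in Z_x$ are the faces of one simplex.

It is enough to map $\widetilde Z$ equivariantly to $\widetilde Y$. Let $y$ be the vertex of type $0$ of
$\mathfrak c$. Relative to $\mathfrak c$, the vertex $\sigma y$ lies in a Schubert cell of dimension at most
$k\leq a$ of the affine Grassmannian of vertices of type $a$. All such cells lie in the Grassmannian of
neighbours of $y$, because in dimension $i\leq a$ both spaces have one cell for each partition of $i$. So
$y\in\widetilde Y$ by (c).
\end{proof}

\section{Patching at the Eisenstein ideal}

\subsection{Selmer groups and auxiliary places}

For $Q\subset\Spl$ finite, let $H^1_Q(M)\subset H^1(F^+,M)$ consist of the classes unramified outside $Q$; in
particular they are unramified at $l$. If $M=\Z/l^N(-m)\otimes\eta^s$ with $1\leq m\leq d-1$, such a class is
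locally trivial at $l$, $\Sigma$ and $w$. Indeed $H^0(F_v,M)=0$ at these places, and by \eqref{e-banal} the
whole of $H^1(F_v,M)$ vanishes above $\Sigma$ and $w$.

\begin{nota}
For $v\in\Spl$ fix a uniformizer $\varpi_v$ and a generator $\zeta_v$ of the roots of unity of $F_v$. Let
$\tau_v$, in the inertia group, and $\phi_v$ lift the Artin symbols of $\zeta_v^d$ and $\varpi_v^d$.
\end{nota}

\begin{lemma}\label{l-selmer}
There is an integer $r$ and, for each $n\geq1$, an ordered set $Q_n\subset\Spl$ of $r$ places with
$q_v\equiv1\bmod l^n$, with the following property. Let $\kk=\F_l(\nu_1,\dots,\nu_r)$, and index the
indeterminates by $Q_n$. For $M=\F_l(-m)\otimes\eta^s$ with $0\leq m\leq d-1$ and $s=0,1$, the map
$$H^1_{Q_n}(M)\otimes\kk\to\kk^r,\qquad\chi\mapsto\bigl(\chi(\tau_v)-\nu_v\chi(\phi_v)\bigr)_{v\in Q_n}$$
is injective.
\end{lemma}

\begin{proof}
Fix $M$. Consider the Selmer group with the condition $\chi(\phi_v)=0$ at the places already chosen for $M$,
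and the unramified condition elsewhere. Assume inductively that it is contained in $H^1_\emptyset(M)$, and that
it contains some $\chi\neq0$. By the Greenberg--Wiles formula the dual Selmer group is at least as large, so it
contains some $\chi^*\neq0$.

Both classes restrict to non zero homomorphisms on the Galois group of $F(\mu_{l^n})$. For non trivial
coefficients this follows from inflation-restriction. For trivial coefficients it holds because $\chi$ is
unramified at $l$. By Chebotarev there is $v\in\Spl$, split in $F(\mu_{l^n})$, at which both are non zero.

A class in the Selmer group relaxed at $v$ is orthogonal to $\chi^*$ at $v$, hence unramified there. So
replacing the unramified condition at $v$ by $\chi(\phi_v)=0$ gives a hyperplane of the previous group. After
$\dim H^1_\emptyset(M)$ steps the Selmer group is zero.

Let $Q_n$ be the disjoint union of the sets chosen for the various $M$. For each $M$ the map of the lemma, made
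homogeneous, is injective at one point of $(\mathbb P^1)^r$. Hence it is injective at the generic point.
\end{proof}

Fix $N$ such that $l^{N-1}$ kills $A_2,\dots,A_d$, and let $n\geq N$.

\begin{lemma}\label{l-basis}
For $2\leq j\leq d$, the group $H^1_{Q_n}(\Z/l^N(1-j)\otimes\eta^j)$ is free of rank $r$ over $\Z/l^N$. It has
a basis $\mathcal X_j$, and $(\Z/l^N)^{Q_n}$ has a basis $(\psi_\chi)_{\chi\in\mathcal X_j}$, such that
$$(\chi(\zeta_v))_v=l^{e_\chi}\psi_\chi,\qquad 0\leq e_\chi<N,\qquad
A_j\simeq\bigoplus_{\chi\in\mathcal X_j}\Z/l^{e_\chi}.$$
The reduction of $\mathcal X_j$ is a basis of $H^1_{Q_n}(\F_l(1-j)\otimes\eta^j)$.
\end{lemma}

Here and below we trivialize the coefficients at $v\in Q_n$, and view $\chi$ as a character of $F_v^\times$.

\begin{proof}
Complex conjugation acts by $-1$ on the coefficients, so the Greenberg--Wiles formula shows that the group has
order at least $l^{Nr}$. Its $l$-torsion is the same group with coefficients in $\F_l$, which has dimension at
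most $r$ by Lemma \ref{l-selmer}. This gives the first and last assertions. The kernel of
$\chi\mapsto(\chi(\zeta_v))_v$ is $H^1_\emptyset$. By Poitou--Tate duality it is dual to $A_j$, the local $H^2$
at $l$ being zero. Now take the Smith normal form.
\end{proof}

\subsection{Patched complexes}\label{s-patch}

Let $\OC$ be the localization of $\Z_l[\nu_1,\dots,\nu_r]$ at $(l)$. It is a discrete valuation ring with
residue field $\kk$. Let $\Lambda=\OC/l^e$. Let $T$ be the diagonal torus of $SL_d$, and let
$\sX=\{x\in\Z^d:\sum x_i=0\}$ be its cocharacter group. Put
$$\Delta=(\sX\otimes\Z_l)^r,\qquad W=(\mathfrak S_d)^r,\qquad\GC=(\sX^r\times\Delta)\rtimes W.$$

For $m\leq n$ define $U_{n,m}\subset H$ as follows. Outside $Q_n$ it is $K_v$. At $v\in Q_n$ it consists of the
elements of the standard Iwahori subgroup whose diagonal entries are $l^m$-th powers. Let $T_{n,m}$ be its
intersection with $T_{Q_n}=\prod_{v\in Q_n}T(F_v)$. The elements $\varpi_v$ and $\zeta_v$ identify the
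normalizer of $T_{Q_n}$, modulo $T_{n,m}$, with $\GC/l^m\Delta$.

The Hecke algebra of $U_{n,m}$ at $Q_n$ has a basis $([g])$ indexed by this group. It is defined by the braid
relations and the relations
$$[s]^2=q_v+[s]\sum_{x\in\F_{q_v}^\times}[\check\alpha_s(x)]$$
for the simple affine reflections \cite{Vig}. If $n\geq m+e$, then $q_v=1$ in $\Lambda$ and the sum is zero. So
\emph{the Hecke algebra over $\Lambda$ is the group algebra of $\GC/l^m\Delta$.} Note three standard
properties.
\begin{itemize}
\item $\GC$ fixes the vectors fixed by $H$.
\item The invariants of $\Delta\rtimes W$ are the vectors fixed by $\prod_{v\in Q_n}K_v$.
\item Projection to the Jacquet module at $Q_n$ identifies the invariants of $U_{n,m}$ with those of $T_{n,m}$,
and the action of $\sX^r\times\Delta$ with that of $T_{Q_n}$.
\end{itemize}

Fix a non principal ultrafilter $\UC$ on the integers $n$. We write $\prod_\UC$ for ultraproducts and
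$\Lambda^\UC$ for the ultrapower of $\Lambda$. Let $\gm$ be the kernel of the degree modulo $l$ in the
spherical Hecke algebra at $\Spl\setminus Q_n$. For a bounded below complex $C$ of smooth
$\Lambda[H]$-modules, with injective resolution $C^\bullet$, put
$$L(C)=\varinjlim_m\ \textstyle\prod_\UC\,(C^\bullet)^{U_{n,m}},\qquad
L_\gm(C)=\displaystyle\varinjlim_m\ \textstyle\prod_\UC\,\bigl((C^\bullet)^{U_{n,m}}\bigr)_\gm .$$
These are complexes of $\Lambda^\UC[\GC]$-modules. Taking cohomology commutes with the ultraproduct and with
the limit.

\begin{nota}
Let $\alpha_{v,i}\in\sX^r$ and $\delta_{v,i}\in\Delta$ be given by the cocharacter
$d\mathbf e_i-\sum_j\mathbf e_j$ in the factor $v$. Let $\gt=\sX^r\otimes\OC$, and define
$$z:\gt\to\OC[\GC],\qquad z(x)=\sum_{v,i}x_{v,i}\,(\delta_{v,i}-\nu_v\alpha_{v,i}).$$
This map is $W$-equivariant and its values commute. For a module or complex $L$ over $\OC[\GC]$, let
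$$S(L)=\Hom_W\bigl(\textstyle\bigwedge^\bullet\gt,L\bigr)$$
be the $W$-invariant part of the Koszul complex of $z$.
\end{nota}

\subsection{Galois representations}

Let $P\subset J$ be open and compact. Let $\AC$ be the $H$-module of locally constant $\OC$-valued functions on
$I(F^+)\backslash I(\A^\infty_{F^+})$ which are invariant under $P$, and under $K$ away from $\Spl$ and $w$.
Put $M_{n,m}=(\AC^{U_{n,m}})_\gm$. Let $\TT_n$ be the image of the spherical Hecke algebra over $\OC$ in the
endomorphisms of $M_{n,n}$. Put $\rho_0=\bigoplus_{i=0}^{d-1}\epsilon^{-i}$ and $t_0=\tr\rho_0$.

An automorphic representation $\pi$ of $I$ contributing to $M_{n,n}$ occurs in the restriction of an
automorphic representation $\tilde\pi$ of the full unitary group, trivial at infinity. To any such $\tilde\pi$
is attached a semisimple $\rho:\Gal(\overline F/F)\to GL_d(\overline\Q_l)$ with the following properties.
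\begin{itemize}
\item $\rho^c\simeq\rho^\vee(1-d)$, and $\rho$ has the Hodge--Tate weights of $\rho_0$.
\item Where $\tilde\pi$ is unramified, $\rho$ is unramified, or crystalline if the place divides $l$.
\item At $v\in\Spl$, $\rho$ corresponds to $\tilde\pi_v|\det|^{(1-d)/2}$ under the local Langlands
correspondence, including the monodromy operator.
\end{itemize}
This combines base change (\cite[App.~A]{Lab1} for division algebras, \cite{Lab2} for hermitian forms) with
\cite{HT,CH,Car}; compare \cite[Prop.~3.3.4]{CHT}.

\begin{lemma}\label{l-galois}
There is a unique twist $\rho_\pi$ of $\rho$ by a character of finite order with
$\overline\rho_\pi^{\,ss}=\overline\rho_0$ and $\det\rho_\pi=\det\rho_0$. It satisfies
$\rho_\pi^c\simeq\rho_\pi^\vee(1-d)$, is crystalline at $l$, and is unramified outside $l$, $\Sigma$, $w$ and
$Q_n$. The function $t=(\tr\rho_\pi)_\pi$ takes its values in $\TT_n$.
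\end{lemma}

\begin{proof}
By Chebotarev, the eigenvalues of $\overline\rho(g)$ are proportional to those of $\overline\rho_0(g)$ for all
$g$. So the normal subgroup $\ker\omega$ acts on $\overline\rho^{\,ss}$ by scalars, and $\overline\rho^{\,ss}$
is a sum of characters which differ by powers of $\omega$. Evaluating at an element $g_0$ such that
$\omega(g_0)$ generates $\F_l^\times$ shows that $\overline\rho^{\,ss}$ is a twist of $\overline\rho_0$. As
$d<l-1$, existence and uniqueness follow. Uniqueness gives the self-duality.

At a place where the level is hyperspecial, some global twist of $\tilde\pi$ is unramified. So $\rho_\pi$ is
locally the twist of an unramified or crystalline representation by a character $\xi$, and $\xi^d=1$ on
inertia. Away from $l$, the reduction of $\xi$ is unramified, so $\xi$ is too. At $l$, Fontaine--Laffaille
theory \cite{FL} says that each $\xi\omega^i$, for $0\leq i\leq d-1$, is on inertia a product of fundamental
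characters with exponents in $[0,d-1]$. As $2d-2<l-1$, this forces $\xi$ to be unramified.

By the Satake isomorphism and Chebotarev, $\TT_n$ contains every integral symmetric polynomial in the
eigenvalues of $g$ which is homogeneous of degree divisible by $d$. If $t_0(g)$ is a unit, Hensel's lemma
applied to $t(g)^d$ gives $t(g)\in\TT_n^\times$, and then the characteristic polynomial of $g$ is defined over
$\TT_n$. This applies to $g_0$. For arbitrary $g$, there are $d$ exponents $m$, distinct modulo $l-1$, for which
$t_0(g_0^mg)$ is a unit. The images of these $g_0^m$ span the algebra $\TT_n[g_0]\simeq\TT_n^d$, by
Vandermonde. So $t(g)$ is a linear combination of the $t(g_0^mg)$.
\end{proof}

Let $R_n$ be the $\TT_n$-algebra generated by the image of $(\rho_\pi)_\pi$, and let $R_n^0$ be its submodule of
elements of trace zero. Consider the ideal
$$\ga_n=l^e\TT_n+\sum_{v\in Q_n}\tr\bigl(R_n^0\,(\tau_v-\nu_v\phi_v)\bigr).$$

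\begin{lemma}\label{l-eis}
If $n\geq e$, then $t(g)-t_0(g)\in\ga_n$ for all $g$.
\end{lemma}

\begin{proof}
We may assume that $A=\TT_n/\ga_n$ is non zero. Let $R$ be the quotient of $R_n\otimes A$ by the kernel of the
trace form. The element $g_0$ provides orthogonal idempotents $\varepsilon_0,\dots,\varepsilon_{d-1}$ with
$\varepsilon_iR\varepsilon_i=A$, and the simple $R$-modules are the $\omega^{-i}$ \cite[\S1.4]{BC}.

In $R$ the element $\tau_v-\nu_v\phi_v$ is scalar, as it is orthogonal to all elements of trace zero. The
anti-involution $g\mapsto\epsilon^{1-d}(g)\,cg^{-1}c$ preserves $t$, so it acts on $R$. Hence
$c\tau_v^{-1}c-\nu_vc\phi_v^{-1}c$ is scalar too.

Consider an $R$-module which is an extension of $\omega^{-i}$ by $\omega^{-j}$, with $j>i$. Let
$\chi\in H^1(F,\kk(i-j))$ be its class. The module is a quotient of a lattice in a crystalline representation
with weights in an interval of length $d-1$. By \cite{FL} it splits at $l$, the weights being in the wrong
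order. The two scalar relations say that both $c$-eigencomponents of $\chi$ satisfy
$\chi(\tau_v)=\nu_v\chi(\phi_v)$. So $\chi=0$ by Lemma \ref{l-selmer}.

It follows that $\varepsilon_jR\varepsilon_i=0$ for $j>i$. Thus $t=\sum_i\epsilon^{-i}\xi_i$, where the $\xi_i$
are $A$-valued characters with trivial reduction and $\prod\xi_i=1$. They are unramified at $l$ by \cite{FL},
and at $\Sigma$ and $w$ by \eqref{e-banal}.

Let $\mathfrak d$ be the ideal generated by all $\xi_i(g)-1$. A linear form on $\mathfrak d\otimes_A\kk$ turns
the $\xi_i-1$ into additive characters $\chi_i$ with sum zero. The quantity $\chi_i(\tau_v)-\nu_v\chi_i(\phi_v)$
does not depend on $i$, so it is zero. The same holds at the conjugate place. Lemma \ref{l-selmer} gives
$\chi_i=0$, whence $\mathfrak d=0$.
\end{proof}

\subsection{Automorphic forms with a generic local condition}

\begin{propo}\label{p-key}
The cohomology of $S(L_\gm(\AC/l))$ is one dimensional over $\kk^\UC$. It is spanned by the constant function,
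in degree $0$.
\end{propo}

\begin{proof}
As $K_\Sigma$ is torsion free, $\AC/l^e$ is acyclic for the open compact subgroups of $H$, and $M_{n,m}$ is
free over $\OC[\Delta/l^m]$. So $L_\gm(\AC/l^e)$ is quasi-isomorphic to the module
$$L_e=\varinjlim_m\ \textstyle\prod_\UC M_{n,m}/l^e .$$
As a $\Delta$-module it is a direct sum of copies of $C^\infty(\Delta,\Lambda^\UC)$. Its dual
$L^*=\Hom(L_e,\Lambda^\UC)$ is therefore a product of copies of $\Lambda^\UC[[\Delta]]$.

\smallskip
\emph{Step 1: the ideal $\prod_\UC\ga_n$ kills the cohomology of $S(L_e)$.} Fix $v$, and drop it from the
notation. Fix $x\in\prod_\UC R_n^0$. We show that $\tr(x(\tau-\nu\phi))$ is homotopic to zero on the dual
complex $(L^*\otimes\bigwedge^\bullet\gt)^W$. Put $D=\prod_{i<j}(\delta_i-\delta_j)$. On
$L^*[1/D]\supset L^*$ define
$$h_i=\tr\Bigl(x\prod_{j\neq i}\frac{\tau-\delta_j}{\delta_i-\delta_j}\Bigr).$$
By Lagrange interpolation, $\sum_ih_i=\tr x=0$.

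In characteristic zero, consider an eigenspace of $\Delta$ in $\pi^{U_{n,m}}$ on which $D\neq0$. Then
$\tilde\pi_v$ is a principal series with distinct inertial characters, and $\rho_\pi$ is locally a sum of
characters. The one with $\tau\mapsto\delta_i$ sends $\phi$ to $\alpha_i$, up to an integral power of $q_v$,
which is $1$ in $\Lambda$. So the two operators
$$D\cdot\tr\Bigl(x(\tau-\delta_i)\prod_{j\neq i}(\tau-\delta_j)\Bigr),\qquad
D\cdot\tr\Bigl(x(\phi-\alpha_i)\prod_{j\neq i}(\tau-\delta_j)\Bigr)$$
vanish on $M_{n,m}/l^e$. Inverting $D$ and summing over $i$, we get
$$\sum_ih_i\,(\delta_i-\nu\alpha_i)=\tr\bigl(x(\tau-\nu\phi)\bigr).$$
Thus exterior product with the $W$-invariant element $h=\sum h_i\mathbf e_i$ is the required homotopy, provided
that it preserves $(L^*\otimes\bigwedge^\bullet\gt)^W$.

Let $f$ belong to this module. Any two factors of $D$ form a regular sequence on $L^*$. By symmetry it is
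therefore enough to show that $h\wedge f$ has no pole along $\delta_1=\delta_2$, after inverting
$D'=D/(\delta_1-\delta_2)$. The $h_i$ with $i\geq3$ have no pole, so neither has $h_1+h_2$. What remains is
$h_1(\mathbf e_1-\mathbf e_2)\wedge f$.

Let $s$ be the transposition $(12)$. Write $f=f_0+(\mathbf e_1-\mathbf e_2)\wedge f_1$ with
$f_0,f_1\in L^*\otimes\bigwedge^\bullet\gt^s$. Only $f_0$ contributes, and its coefficients lie in $(L^*)^s$.
So we must show that
$$\Psi=D'\cdot\tr\Bigl(x\prod_{j\geq2}(\tau-\delta_j)\Bigr)$$
kills $\bigl(L^*/(\delta_1-\delta_2)\bigr)^s$. Dually, $\Psi$ must kill the elements of $L_e$ fixed by $s$ and
by $\delta_1\delta_2^{-1}$.

These elements are represented by functions invariant under the copy of $SL_2(\OC_v)$ attached to $s$, and
such functions lift to characteristic zero. Consider a $\Delta$-eigenvector among the lifts with $D'\neq0$. Then
$\tilde\pi_v=\pi_2\times\chi_3\times\dots\times\chi_d$, where $\pi_2$ has a vector fixed by $SL_2(\OC_v)$. So
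the monodromy operator vanishes, $\rho_\pi(\tau)$ is semisimple with eigenvalues among
$\delta_2,\dots,\delta_d$, and $\Psi=0$.

\smallskip
\emph{Step 2: the cohomology is concentrated in degree $0$.} Let $e=1$ and $g=r(d-1)$. The $g$ elements
$$\sum_i\delta_{v,i}^j-d=t(\tau_v^j)-t_0(\tau_v^j)\qquad(v\in Q_n,\ 1\leq j\leq d-1)$$
form a $W$-invariant system of parameters of $\kk^\UC[[\Delta]]$. Their Koszul cohomology on each term of
$S(L_1)$ lies in degree $0$. As $S(L_1)$ lives in degrees $[0,g]$, so does its Koszul hypercohomology. On the
other hand these elements kill $H^*(S(L_1))$, by Step 1 and Lemma \ref{l-eis}. If $i$ is the top degree in
which $S(L_1)$ has cohomology, the hypercohomology is then non zero in degree $i+g$. So $i=0$. By d\'evissage,
\begin{equation}\label{e-length}
\operatorname{length}H^0(S(L_e))=e\cdot\dim H^0(S(L_1))\qquad\text{for all } e .
\end{equation}

\emph{Step 3: the dimension.} Fix $v_0\in\Spl$; it is not in $Q_n$ for large $n$. Let $\mathsf T$ be a non
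trivial double coset operator at $v_0$, minus its degree. It acts through a polynomial in values of $t$ which
vanishes for $t=t_0$, so it lies in $\ga_n$. Hence $H^0(S(L_e))$ is contained in the limit of the ultraproducts
of the modules
$$\bigl\{f\in(M_{n,m}/l^e)^W:\ z(\gt)f=0,\ \mathsf Tf=0\bigr\}.$$
Each is the kernel of a matrix with entries in $(\Z/l^e)[\nu]$. Fitting ideals show that its length can only
increase when we specialize to $\nu=0$. At $\nu=0$ the equations say that $f$ is fixed by $\Delta\rtimes W$ and
killed by $\mathsf T$. So $f$ is a function modulo $l^e$ at the original level, which does not depend on $n$
or $m$.

In characteristic zero the kernel of $\mathsf T$ consists of the constants, by the maximum principle and strong
approximation. So the length is at most $e+O(1)$. By \eqref{e-length} we get $\dim H^0(S(L_1))\leq1$, and the
constant function gives equality.
\end{proof}

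\begin{nota}
From now on $\widetilde Y$ is either the scheme of \S\ref{s-basic} or the building $\BC$, and
$Y_K=\Gamma_K\backslash\widetilde Y$. We assume that the tower $Y$ is trivial below $n_0$, with
$1\leq n_0\leq k$. We put $C=C(Y,\kk)$ and $\Omega=H_J^*(\widetilde Y,\Z_l)\otimes\kk^\UC$.
\end{nota}

\begin{corol}\label{c-key}
The natural map $\Omega^i\to H^i(S(L(C)))$ is bijective for $i<n_0$ and injective for $i=n_0$.
\end{corol}

\begin{proof}
The pullback $R\Gamma_J(\widetilde Y,\kk)\to C$ lands in the $H$-invariants, which are killed by $z$. This
defines the map. Filter both sides by the strata $J\times^PZ$, or by the orbits of open simplices. Let $P^+$ be
the pro-unipotent radical of $P$. On a graded piece the map is
$$R\Gamma_c(Z)^{P/P^+}\to\bigl(R\Gamma_c(Z)\otimes\AC/l\bigr)^{P/P^+},$$
where $\AC$ has level $P^+$ at $w$. As $P/P^+$ has order prime to $l$, Proposition \ref{p-key} shows that
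$\Omega\to H^*(S(L_\gm(C)))$ is bijective in all degrees.

It remains to remove the localization. On the cohomology of $K_v$ with trivial coefficients, the double coset
of $g=\lambda(\varpi_v)$ acts by its degree. Indeed the centralizer of $g$ in $K_v$ has index prime to $l$ in
$K_v\cap gK_vg^{-1}$, so the two pullbacks agree. Hence $H^i(Y_U,\kk)$ is supported at $\gm$ for $i<n_0$. The
map $L(C)\to L_\gm(C)$ is surjective on cohomology, so its fibre lies in degrees at least $n_0$. The corollary
follows.
\end{proof}

\section{Torsion in the cohomology}

\subsection{Construction of the classes}

In this subsection $Q=Q_n$, $G_Q=\prod_{v\in Q}SL_d(F_v)$ and $K_Q=\prod_{v\in Q}K_v$. The coefficients are
$\Z/l^N$ unless we say otherwise. Let $\beta_{v,i}\in H^2(T(F_v))$ be the class of the extension obtained by
extracting an $l^N$-th root of the coordinate $t_{v,i}$. Its restriction to $T(\OC_v)$ extends to the Iwahori
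subgroup, and so defines a class on $Y_{U_{n,m}}$.

Let $s_j$ be the $j$-th Newton polynomial in the \'etale Chern classes. For the standard representation of
$SL_d(F_v)$ it is a continuous class,
$$s_j\in H^{2j}\bigl(SL_d(F_v)\times\Gal(\overline F_v/F_v)\bigr).$$
Continuity holds because \'etale maps of $F_v$-varieties are local homeomorphisms on $F_v$-points; compare
\cite{Del}. On the torus $s_j$ restricts to $\sum_i(\beta_{v,i}+\iota_{v,i})^j$, where $\iota_{v,i}$ is the
Kummer class of $t_{v,i}$, of bidegree $(1,1)$.

Let $\psi=(\psi_v)_{v\in Q}$ be a family of characters of the groups $F_v^\times$. Take the cup product of $s_j$
with $\psi_v$, apply the local invariant, sum over $v$ and divide by $\pm j$. We obtain a class
$\gamma_j(\psi)\in H^{2j-1}(G_Q)$ with
\begin{equation}\label{e-gamma}
\gamma_j(\psi)|_{T_Q}=\sum_{v,i}\beta_{v,i}^{\,j-1}\cup\psi_v(t_{v,i}).
\end{equation}
The index of $T(\OC_v)$ in $K_v$ is prime to $l$. So $\gamma_j(\psi)|_{K_Q}$ depends only on the vector
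$(\psi_v(\zeta_v))_v$, and it depends on it linearly.

\begin{propo}\label{p-classes}
Let $m\geq1$ and let $n$ be large.
\begin{enumerate}[(1)]
\item For $1\leq j\leq d$ we have $\sum_i\beta_{v,i}^{\,j}=0$ in $H^{2j}(Y_{U_{n,m}},\F_l)$.
\item For $\chi\in\mathcal X_j$ there is a $W$-invariant class $c_\chi\in H^{2j-2}(Y_{U_{n,m}},\F_l)$ such that
$$t\cdot c_\chi=c_\chi+\sum_{v,i}\chi(t_{v,i})\,\beta_{v,i}^{\,j-1}\qquad(t\in T_Q).$$
\item If $e_\chi>0$, then $c_\chi$ comes from a class $u_\chi\in H^{2j-2}(Y_K,\Z/l^{e_\chi})$ whose Bockstein
in $H^{2j-1}(Y_K,\F_l)$ is $\pm\gamma_j(\psi_\chi)$.
\end{enumerate}
\end{propo}

\begin{proof}
The group $\Gamma'=I(F^+)\cap K^{w,Q}$ acts on an order of $B$ over $\OC'=\OC_F[1/l\Sigma wQ]$. Locally this
representation is a sum of $d$ copies of the standard one. After dividing by $d$ we get global classes
\cite{Sou}
$$s_j\in H^{2j}\bigl(B\Gamma'\times\Spec\OC',\Z/l^N(j)\bigr).$$
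The restriction of $s_j$ to $B\Gamma'\times\Spec\overline F$ is a Galois invariant element of
$H^{2j}(\Gamma')(j)$. It is zero because $\omega^j\neq1$. This proves (1).

Let $\chi\in\mathcal X_j$ and $y\in H_{2j-1}(\Gamma')$. The slant product $s_j/y$ lies in
$H^1(\OC',\Z/l^N(j))$, and the local invariants of $(s_j/y)\cup\chi$ add up to zero. They vanish outside $Q$,
where either both classes are unramified or $\chi$ is trivial. The two places above $v\in Q$ contribute
equally, since both $s_j$ and $\chi$ change by $(-1)^j$. So $\gamma_j(\chi)$ vanishes on $\Gamma'$.

Let $E^\bullet$ be an injective resolution of the trivial $G_Q$-module. Let $C^\bullet\supset E^\bullet$ be a
complex of injective $G_Q$-modules computing the cohomology of $Y$ at infinite level at $Q$. Its
$G_Q$-invariants compute $H^*_{\Gamma'}(\widetilde Y)$. So there is a $G_Q$-invariant cochain
$f\in C^{2j-2}$ such that $df$ lies in $E^{2j-1}$ and represents $\gamma_j(\chi)$.

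By \eqref{e-gamma} this class vanishes modulo $l$ on $U_{n,m}$. So $df\equiv df'\pmod l$ for some
$U_{n,m}$-invariant $f'\in E^{2j-2}$, which we may average over $W$. Then $f-f'$ is a $W$-invariant cocycle
modulo $l$, and
$$t(f-f')-(f-f')=f'-tf'.$$
In the Jacquet module of $E^\bullet$, the class of the right side in $H^{2j-2}(T_{n,m},\F_l)$ is, up to a fixed
sign, the slant product of $\gamma_j(\chi)|_{T_Q}$ with $t$. By \eqref{e-gamma}, $c_\chi=\pm[f-f']$ satisfies
(2).

If $e_\chi>0$, then $\gamma_j(\chi)=l^{e_\chi}\gamma_j(\psi_\chi)$ on $K_Q$. We can thus choose $f'$ invariant
under $K_Q$, with $d(f-f')$ equal to $l^{e_\chi}$ times a cocycle representing $\gamma_j(\psi_\chi)$. This
gives (3).
\end{proof}

The values of the $\chi$ at $\zeta_v$ and $\varpi_v$, the $e_\chi$, the $\psi_\chi$ and the $u_\chi$ range over
finite sets. We may therefore assume that they do not depend on $n$, for $n$ in a set belonging to $\UC$.

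\subsection{Cohomology of the patched complex}

Let $\sH=H^*(L(C))$, a graded ring with a linear action of $\GC$. Let $V=\bigoplus_{j=2}^dV_j$, where $V_j$ is
the $\kk^\UC$-vector space with basis $(c_\chi)_{\chi\in\mathcal X_j}$, in degree $2j-2$. Let $\sC$ be the
quotient of $\kk^\UC[\beta_{v,i}]$ by the $W$-invariants of positive degree. Put
$$\sM=\Omega\otimes\Sym V\otimes\sC .$$
Let $\GC$ act on $\sM$ by ring automorphisms, as follows. It fixes $\Omega$, it acts on $\sC$ through $W$, and
it acts on the $c_\chi$ as in Proposition \ref{p-classes}(2). That proposition gives a ring homomorphism
$\sM\to\sH$.

\begin{lemma}\label{l-equiv}
In degrees at most $n_0$ the map $\sM\to\sH$ is $\GC$-equivariant.
\end{lemma}

\begin{proof}
This holds on the generators. So it is enough to show that $g(xy)=g(x)g(y)$ for classes $x,y$ of degree less
than $n_0$. It is clear for $g\in\Delta$, which acts by deck transformations. Let $s$ be a simple affine
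reflection, $U=U_{n,m}$ and $U'=U\cap sUs^{-1}$. Then $[s]=\mathrm{cores}\circ s\circ\mathrm{res}$, and $U'$ has
index $q_v\equiv1$ in $U$. The groups $U$ and $U'$ have the same cohomology with trivial coefficients. As $Y$ is
trivial below $n_0$, restriction from $Y_U$ to $Y_{U'}$ is bijective in degrees less than $n_0$. Hence
$s\circ\mathrm{res}=\mathrm{res}\circ[s]$ on $x$ and on $y$, and the claim follows.
\end{proof}

\begin{lemma}\label{l-coinv}
The product map $\sC\otimes\sH^W\to\sH$ is bijective in degrees less than $n_0$. In degree $n_0$ it is
injective on $\sC^{>0}\otimes\sH^W$.
\end{lemma}

\begin{proof}
Lift $\sC$ to a graded $W$-stable subspace of $\mathsf P=\kk^\UC[\beta_{v,i}]/(\sum_i\beta_{v,i})_v$. The
product map then makes sense for any complex in place of $C$. The classes of degree one of $T_{n,m}$ die on
$T_{n,m+1}$. So for a trivial $H$-module the patched cohomology is the tensor product of $\mathsf P$ with a
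graded space on which $W$ acts trivially. In this case the map is bijective, by Chevalley's theorem. By the
five lemma it is bijective for the truncation $\tau_{<n_0}C$. Finally $H^i(L(\tau_{<n_0}C))\to\sH^i$ is
bijective for $i<n_0$ and injective for $i=n_0$.
\end{proof}

By Solomon's theorem \cite{Sol}, which holds here because $l\nmid|W|$, the algebra
$(\sC\otimes\bigwedge^\bullet\gt^*)^W$ is the exterior algebra on the elements
$$\theta_{v,j}=\sum_i\beta_{v,i}^{\,j-1}\,\mathbf e_{v,i}^*\qquad(2\leq j\leq d).$$

\begin{lemma}\label{l-model}
For $i\leq n_0$, the complex $S(\sM^i)$ is a resolution of $\Omega^i$.
\end{lemma}

\begin{proof}
We have $S(\sM)=\Omega\otimes\Sym V\otimes\bigwedge[\theta_{v,j}]$. Filter it by the weight, defined as the
total degree in $V$ and the $\theta_{v,j}$. The graded differential is the derivation given by
$$c_\chi\mapsto\sum_v\bigl(\chi(\tau_v)-\nu_v\chi(\phi_v)\bigr)\theta_{v,j}\qquad(\chi\in\mathcal X_j).$$
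By Lemmas \ref{l-selmer} and \ref{l-basis}, it maps $V$ isomorphically onto the span of the $\theta_{v,j}$. The
graded complex is thus the de Rham complex of $\Sym V$, tensored with $\Omega$. The weights occurring in
$S(\sM^i)$ are at most $i/2<l$, so the Poincar\'e lemma applies.
\end{proof}

\begin{propo}\label{p-model}
The map $\sM^i\to\sH^i$ is bijective for $i<n_0$ and injective for $i=n_0$.
\end{propo}

\begin{proof}
We argue by induction on $i$. Say that a map is \emph{correct} if it is injective, and moreover surjective when
$i<n_0$. By Lemma \ref{l-coinv} and the induction hypothesis, $\sM^i\to\sH^i$ is correct on every non trivial
isotypic component for $W$. For $s\geq1$ the representation $\bigwedge^s\gt$ has no invariants. So
$S^s(\sM^i)\to S^s(\sH^i)$ is correct for $s\geq1$.

Consider the spectral sequence $E_1^{s,t}=S^s(\sH^t)\Rightarrow H^{s+t}(S(L(C)))$. By induction and Lemma
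\ref{l-model}, $E_2^{s,t}=0$ for $s\geq1$ and $t<i$. Hence
$$H^i(S(L(C)))=\ker\bigl(S^0(\sH^i)\to S^1(\sH^i)\bigr).$$
By Corollary \ref{c-key} the map from $\Omega^i$ to this kernel is correct. Compare with the exact sequence
$$0\to\Omega^i\to S^0(\sM^i)\to S^1(\sM^i)\to S^2(\sM^i).$$
A diagram chase shows that $S^0(\sM^i)\to S^0(\sH^i)$ is correct. This is the map on $W$-invariants.
\end{proof}

\subsection{Main result}

\begin{propo}\label{p-modl}
Let $\mathsf F$ be the free graded commutative $\F_l$-algebra on the classes $u_\chi$ and their Bocksteins, for
the $\chi$ with $e_\chi>0$. The product map
$$H_J^*(\widetilde Y,\F_l)\otimes\mathsf F\to H^*(Y_K,\F_l)$$
is bijective in degrees less than $n_0$ and injective in degree $n_0$.
\end{propo}

\begin{proof}
Passing to the limit in the Cartan--Leray spectral sequences of the covers $Y_{U_{n,m}}\to Y_{U_{n,0}}$ gives a
multiplicative spectral sequence with $E_2^{s,t}=H^s(\Delta,\sH^t)$. The group $W$ acts linearly on it, and the
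invariant part converges to $H^*(Y_K,\F_l)\otimes\kk^\UC$. For $t<n_0$ we may replace $\sH^t$ by $\sM^t$.

To compute $H^*(\Delta,\sM^t)^W$, filter $\sM$ by the degree in $V$. The graded pieces are trivial
$\Delta$-modules, so the first page is again $\Omega\otimes\Sym V\otimes\bigwedge[\theta_{v,j}]$. The first
differential is now
$$c_\chi\mapsto\sum_v\chi(\zeta_v)\theta_{v,j}=l^{e_\chi}\theta_\chi,\qquad\text{where }
\theta_\chi=\sum_v\psi_{\chi,v}\,\theta_{v,j}.$$
The $\theta_\chi$ form a basis of the span of the $\theta_{v,j}$. By the Poincar\'e lemma in the variables with
$e_\chi=0$, the next page is, in our range, the free $\Omega$-algebra on the $c_\chi$ and $\theta_\chi$ with
$e_\chi>0$.

Each of these generators is the leading term of a class on $Y_K$. For $\Omega$ this is clear. For $c_\chi$ the
class is $u_\chi$, and for $\theta_\chi$ it is $\gamma_j(\psi_\chi)$, by \eqref{e-gamma}. By multiplicativity
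their products support no further differential in either spectral sequence. So all differentials leaving the
invariant part of the rows $t<n_0$ vanish. This gives bijectivity in degrees less than $n_0$.

In total degree $n_0$, a monomial involving some $\theta_\chi$ lies in a row $t<n_0$, and no differential
reaches it. The other monomials are linearly independent in $\sH^{n_0}$, by Proposition \ref{p-model}. This
gives injectivity.
\end{proof}

Write $H_i(Y_K,\Z_l)$ for the homology of the dual of $R\Gamma(Y_K,\Z_l)$. Consider a map of perfect
$\Z_l$-complexes which, modulo $l$, is bijective on cohomology in degrees less than $n_0$ and injective in
degree $n_0$. Its dual is bijective on $H_i$ for $i<n_0$.

\begin{thm}\label{t-main}
If the tower $Y$ is trivial below $n_0\leq k$, then for $i<n_0$
$$H_i(Y_K,\Z_l)\simeq\bigoplus_{s+t=i}H^s_J(\widetilde Y,\Z_l)^\vee\otimes H_t(\KC,\Z_l).$$
\end{thm}

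\begin{proof}
The class $u_\chi$ defines a map to $R\Gamma(Y_K,\Z_l)$ from the complex
$[\Z_l\xrightarrow{\,l^{e_\chi}}\Z_l]$, placed in degrees $2j-2$ and $2j-1$. Let $P$ be the direct sum of these
complexes. For $m<l$ the complex $\Sym^mP$ is a summand of $P^{\otimes m}$, so cup product gives a map
$$H^*_J(\widetilde Y,\Z_l)\otimes\bigoplus_{m<l}\Sym^mP\longrightarrow R\Gamma(Y_K,\Z_l).$$
In degrees at most $n_0$, its reduction modulo $l$ is the map of Proposition \ref{p-modl}. So its dual is
bijective on $H_i$ for $i<n_0$.

By Lemma \ref{l-basis}, $\KC$ is the product of the spaces $K(\Z/l^{e_\chi},2j-2)$. By Cartan's computation, its
mod $l$ cohomology is free on the fundamental classes and their Bocksteins in degrees less than $2l$. So the
same construction identifies $H_i(\KC,\Z_l)$ with the homology of the dual of $\bigoplus_{m<l}\Sym^mP$, for
$i<n_0$.
\end{proof}

\begin{proof}[Proof of the theorem of the introduction]
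(1) By Proposition \ref{p-trivial} and \eqref{e-lef}, the tower $Y$ of \S\ref{s-basic} is trivial below
$\min(a,k)$, and $H_i(Y_K,\Z_l)=H_i(X_K,\Z_l)$ for $i<k$. Apply Theorem \ref{t-main} and Lemma \ref{l-omega}.

(2) If $d$ is odd, let $a=k$. If $d$ is even, let $a$ be the odd one among $k$ and $k+1$; in this case $I$ is
not quasi-split at $w$. By the classification of unitary groups \cite[\S2]{Clo}, there is an inner form $G$ of
signature $(a,d-a)$ which is unramified at $w$ and isomorphic to $I$ at the other finite places. By the Hasse
principle, the group attached to its basic locus is $I$.

By Proposition \ref{p-building}(2) and \eqref{e-lef}, $H^i(\Gamma_K,\F_l)$ embeds in $H^i(X_K,\F_l)$ for $i<k$,
equivariantly and at all levels. By Proposition \ref{p-trivial}, the tower $\Gamma_K\backslash\BC$ is therefore
trivial below $k$. Apply Theorem \ref{t-main} and Lemma \ref{l-omega} to $\widetilde Y=\BC$.

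(3) For $a=1$ the group $J$ has rank $k$. Combine (2) with Proposition \ref{p-building}(1) and \eqref{e-lef}.
\end{proof}

\rem Take $F=\Q(\sqrt{-1})$, $d=27$, $\Sigma=\{2,5\}$, and $B$ a division algebra ramified above $5$. The prime
$l=61$ is good, as $2$ and $5$ have orders $60$ and $30$ modulo $61$. For $j=2,\dots,7$ the values
$L(1-j,\eta^j)$ are
$$-\tfrac1{12},\quad-\tfrac12,\quad\tfrac1{120},\quad\tfrac52,\quad-\tfrac1{252},\quad-\tfrac{61}2 .$$
So in signature $(13,14)$ the homology of $X_K$ has no $61$-torsion in degrees less than $12$, and its
$61$-primary torsion in degree $12$ is $\Z/61$. For the KHT variety of signature $(1,26)$, the group $\Z/61$ is
a direct summand of $H_{12}(X_K,\Z)$. Both statements hold for every torsion free $K_\Sigma$.

\begin{thebibliography}{99}

\bibitem{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic
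Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem{BC} J.~Bella\"{\i}che, G.~Chenevier, \emph{Families of Galois representations and Selmer groups},
Ast\'erisque 324 (2009).

\bibitem{BW} A.~Borel, N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of
reductive groups}, 2nd ed., AMS, 2000.

\bibitem{Boy1} P.~Boyer, \emph{Construction of torsion cohomology classes for KHT Shimura varieties}, arXiv
preprint, March 2019.

\bibitem{Boy2} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de
Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{Cal} F.~Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015).

\bibitem{CV} F.~Calegari, A.~Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409
(2019); numbering of arXiv:1212.3847.

\bibitem{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke
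Math. J. 161 (2012).

\bibitem{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura
varieties}, Ann. of Math. 186 (2017).

\bibitem{CH} G.~Chenevier, M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J.
Math. 1 (2013).

\bibitem{Clo} L.~Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes
autoduales de $GL(n)$}, Publ. Math. IH\'ES 73 (1991).

\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$
Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{Del} P.~Deligne, \emph{Extensions centrales de groupes alg\'ebriques simplement connexes et
cohomologie galoisienne}, Publ. Math. IH\'ES 84 (1996).

\bibitem{Dud} O.~Dudas, \emph{Coxeter orbits and Brauer trees}, Adv. Math. 229 (2012).

\bibitem{DF} W.~Dwyer, E.~Friedlander, \emph{Algebraic and etale $K$-theory}, Trans. AMS 292 (1985).

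\bibitem{FL} J.-M.~Fontaine, G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. ENS
15 (1982).

\bibitem{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic
groups}, Ann. of Math. 97 (1973).

\bibitem{GK} W.~Goldring, J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois
representations}, Invent. Math. 217 (2019).

\bibitem{GH} U.~G\"ortz, X.~He, \emph{Basic loci of Coxeter type in Shimura varieties}, Camb. J. Math. 3
(2015).

\bibitem{GHN} U.~G\"ortz, X.~He, S.~Nie, \emph{Fully Hodge--Newton decomposable Shimura varieties}, Peking
Math. J. 2 (2019).

\bibitem{HR} S.~Hamblen, R.~Ramakrishna, \emph{Deformations of certain reducible Galois representations, II},
Amer. J. Math. 130 (2008).

\bibitem{HT} M.~Harris, R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of
Math. Studies 151, 2001.

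\bibitem{Hut} K.~Hutchinson, \emph{The second homology of $SL_2$ of $S$-integers}, arXiv:1412.0953.

\bibitem{Lab1} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999);
Appendix A with L.~Clozel.

\bibitem{Lab2} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in \emph{On the
stabilization of the trace formula}, International Press, 2011.

\bibitem{Lus} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).

\bibitem{MR} B.~Mazur, K.~Rubin, \emph{Kolyvagin systems}, Mem. AMS 168 (2004).

\bibitem{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141,
1996.

\bibitem{Sch1} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math.
182 (2015).

\bibitem{Sch2} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. ENS 51 (2018).

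\bibitem{Sol} L.~Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. 22 (1963).

\bibitem{Sou} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie
\'etale}, Invent. Math. 55 (1979).

\bibitem{TW} R.~Taylor, A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141
(1995).

\bibitem{ViW} E.~Viehmann, T.~Wedhorn, \emph{Ekedahl--Oort and Newton strata for Shimura varieties of PEL
type}, Math. Ann. 356 (2013).

\bibitem{Vig} M.-F.~Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular
$\overline\F_p$-representations}, Math. Ann. 331 (2005).

\bibitem{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{VoW} I.~Vollaard, T.~Wedhorn, \emph{The supersingular locus of the Shimura variety of $GU(1,n-1)$,
II}, Invent. Math. 184 (2011).

\bibitem{Wil} A.~Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990).

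\end{thebibliography}

\end{document}
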